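\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\setlist[enumerate,1]{itemsep=0pt,label=(\alph*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\kS}{\mathfrak{S}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{Optimal cutoff on Cayley graphs of symmetric groups of every degree via list recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}
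\maketitle

\begin{abstract}
For every $D\geq 3$, we construct $D$-regular Cayley graphs of the symmetric groups $\kS_n$ on which the simple random walk has a total variation cutoff at time $\frac{D}{D-2}\log_{D-1}n!$. No $D$-regular graph with $n!$ vertices mixes asymptotically faster. In particular, one permutation, its inverse and one involution can shuffle $n$ cards in $(3+o(1))\,n\log_2 n$ steps. For such walks the eigenvalues are not given by characters. We prove instead that the first steps of the walk can be recovered from the order of the deck until the deck is nearly mixed, so that almost no entropy is lost on the way.
\end{abstract}

\section{Introduction}

Let $S$ be a symmetric generating set of $\kS_n$ with $D$ elements. Let $s_1,s_2,\ldots$ be independent uniform elements of $S$. Denote the simple random walk by $X_t=s_t\cdots s_1$, its law by $\mu_t$, and the total variation distance from $\mu_t$ to the uniform measure by $d_S(t)$. A sequence of such walks has a \textit{cutoff} at time $t_n$ if, for every $\eps>0$, this distance tends to $1$ at time $(1-\eps)t_n$ and to $0$ at time $(1+\eps)t_n$. We say that $S$ has \textit{gap} $\gamma$ if all non-trivial eigenvalues of the walk have modulus at most $1-\gamma$.

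\medskip

When $S$ is a conjugacy class, the eigenvalues are the renormalized characters. Since the work of Diaconis and Shahshahani \cite{DS81}, this has been a major motivation for uniform character bounds such as those of \cite{Roi96,LaS08}. Both subjects are now well understood. For balanced diagrams, the bounds of Féray and Śniady \cite{FS11} were improved by Teyssier \cite{Tey25}, who then proved the Moore--Russell conjecture \cite{Tey26b}. Cutoffs for conjugacy classes, and their profiles, are established in \cite{OTT25,Tey26a}.

Much less is known when $D$ is bounded. Using character bounds as one ingredient, Kassabov \cite{Kas07} found generating sets of bounded size whose Cayley graphs are expanders, and the degree was recently lowered to $3$ in \cite{Cub26}. This gives mixing times of the right order $n\ln n$, but gives neither the constant nor a cutoff.

There is a natural target for the constant. On the $D$-regular tree the walk produces entropy at rate
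\begin{equation}
h=\frac{D-2}{D}\ln(D-1).
\end{equation}
Hence no $D$-regular graph with $n!$ vertices can mix before time $(1-o(1))t_n$, where
\begin{equation}\label{eq: tn}
t_n=\frac{n\ln n}{h}\sim \frac{D}{D-2}\log_{D-1}n!.
\end{equation}
This lower bound is attained by random regular graphs \cite{LS10} and by Ramanujan graphs \cite{LP16}. Cutoff at an entropic time is also known for many random Cayley graphs of diverging degree, see \cite{HOT21,Zhu26}. For transitive graphs of bounded degree, the question is notoriously hard without a nearly optimal spectral bound, see the discussion of \cite[Problem 2.3]{Sal25}. We are not aware of any bounded generating sets of $\kS_n$ for which cutoff was known.

Our main result is that the lower bound is attained on $\kS_n$, in every degree.

\begin{theorem}\label{thm: main}
Let $D\geq 3$. There exist symmetric generating sets $S_n\subset\kS_n$, of size $D$ for all large $n$, for which the simple random walk has a cutoff at time $\frac{D}{D-2}\log_{D-1}n!$.
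\end{theorem}

Theorem \ref{thm: main} follows by a diagonal argument from the next statement, in which the graphs are expanders.

\begin{theorem}\label{thm: expanders}
Let $D\geq 3$ and $\eps>0$. There exists $\gamma>0$ such that, for all large $n$, some symmetric generating set $S\subset\kS_n$ of size $D$ has gap $\gamma$ and satisfies $d_S(\lfloor(1+\eps)t_n\rfloor)\leq\eps$.
\end{theorem}

Both theorems are proved in Section \ref{s: proof main}. They rest on a lower bound for the Shannon entropy $H(X_t)$: as long as the walk sits on atoms much larger than $1/n!$, it produces entropy nearly as fast as on the tree.

\begin{theorem}\label{thm: entropy}
Let $D\geq 3$ and $\eps>0$. There exists $\gamma>0$ such that the following holds. For every $\delta>0$ and all large $n$, some symmetric generating set $S\subset\kS_n$ of size $D$ has gap $\gamma$ and satisfies, for all $t\geq 0$,
\begin{equation}
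H(X_{t+1})-H(X_t)\geq h\,\bbP\left(\mu_t(X_t)\geq n^{-(1-\delta)n}\right)-\eps.
\end{equation}
\end{theorem}

The generators are built in Section \ref{s: generators}. They consist of a permutation with short cycles and of involutions that are random on most points. A few long relations ensure that the walk, now and then, shuffles the cards in a fixed set $U$ of $m$ positions without moving the others.

Suppose that this happens after a first word of length about $C\ln n$. If the final deck is far from mixed, then after looking at some of the cards one can narrow down the card in a typical position to a list of $n^{1-\delta}$ candidates. The unseen cards that were shuffled together are exchangeable, so one list contains many of them. This is shown in Section \ref{s: entropy}. On the other hand, we show in Section \ref{s: list} that few words can bring many cards of a given short list into $U$. In coding theory such a property is called \textit{list recovery}. Together, the two facts almost determine the first word.

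\medskip

Deducing cutoff from entropy growth and a spectral gap is a known strategy, see \cite{Oza20,BL22,Alt26}. Revealing cards one at a time in the chain rule for entropy is central in the work of Morris \cite{Mor09}, and Lemma \ref{lem: lossy} is a form of the pinning argument of \cite{Mon08}. As in \cite{Cub26}, our gap comes from writing Kassabov's generators as words of bounded length.

\section*{Notation}

The degree $D$ is fixed and all constants may depend on it. We write $[n]=\{1,\ldots,n\}$, $\Alt(P)$ for the group of even permutations of a set $P$, and $I(\cdot\,;\cdot)$ for mutual information. ``With high probability'' always refers to the random choice of the generators, as $n\to\infty$ with all other parameters fixed.

Words are written in the alphabet $\{a,a^{-1},b_1,\ldots,b_{D-2}\}$, where $b_i^{-1}=b_i$. Their letters are read in the order in which they are applied, from right to left. A word is \textit{reduced} if no letter is next to its inverse, so that reduced words are the vertices of the $D$-regular tree. Let $\bar w_t$ be the reduced form of a uniform word of length $t$. Its length is $\frac{D-2}{D}t+o(t)$ in probability, and it is uniform given its length. Hence
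\begin{equation}\label{eq: tree}
H(\bar w_t)=ht+o(t),\quad\text{and $\bar w_t$ lies in a fixed set of size $e^{ht+o(t)}$ with probability $1-o(1)$.}
\end{equation}

\section{The generating sets}\label{s: generators}

\subsection{Two known results}

By Kassabov's theorem \cite{Kas07}, the groups $\Alt([N])$ have generating sets $K_N$ of bounded size whose Kazhdan constants are bounded away from $0$. Thus, for every vector $v$ of every unitary representation,
\begin{equation}\label{eq: Kassabov}
\max_{\sigma\in\Alt([N])}\|\sigma v-v\|\leq O(1)\max_{\sigma\in K_N}\|\sigma v-v\|.
\end{equation}
Liebeck and Shalev \cite[Theorem 1.1]{LiS01} proved that if $\mathcal C$ is a non-trivial normal subset of a non-abelian finite simple group $G$, then each element of $G$ is a product of $O(\ln|G|/\ln|\mathcal C|)$ elements of $\mathcal C$. When $4$ divides $N$, every element of $\Alt([N])$ is therefore a product of $O(1)$ fixed point free involutions.

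Consequently there is a universal constant $R$ with the following property. For every large multiple $N$ of $4$, there are fixed point free involutions $\iota_1,\ldots,\iota_R$ of $[N]$ such that each element of $K_N$, and each of the cycles $(1\,2\,3)$ and $(1\,2\,\cdots\,N-1)$, is a product of at most $R$ of them.

\subsection{Definition of the generators}

Let $\rho\geq 10$ be an integer. Set $k=(2R+2)\rho$, $M=k(k+1)$ and $f=2k+1$. Then $k$ and $M$ are even, and $f$ is coprime to $M$. For large $n$, write $n=(M+2)q+r$, where $M$ divides $q$ and $2M\leq r<2M+M(M+2)$. Split the $n$ positions as
\begin{equation}
[n]=V\sqcup E\sqcup Q,\qquad V=(\bbZ/M\bbZ)\times[q],\quad |E|=2q,\quad |Q|=r.
\end{equation}
The first coordinate of a point of $V$ is its \textit{level}.

The permutation $a$ adds $1$ to the level on $V$, has cycles of length $2M$ on $E$, and has cycles of lengths $k$ and $k+1$ on $Q$. The number of $k$-cycles is only constrained modulo the odd number $k+1$, and $r\geq 2M$, so we can choose its parity. We do this so that $a$ has sign $-(-1)^{\lfloor n/2\rfloor}$. Note that $a^M$ is a fixed point free involution of $E$ and is the identity elsewhere.

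Let $P=\{0,f\}\times[q]$. Identify $P$ with $[2q]$ so that $(0,x)$ corresponds to $x$, and view $\iota_1,\ldots,\iota_R$ as permutations of $[n]$ with support $P$. Set $P_j=a^{j\rho}P$. The sets $E,P_2,P_3,\ldots,P_{2R}$ are disjoint, and we call their points \textit{special}. There are at most $n/2$ special points. The special levels are at distance at least $\rho$ from one another, and at least $2\rho$ from level $0$.

We let $b_1$ exchange $E$ with $P_2$, and $P_{2j+1}$ with $P_{2j+2}$ for $1\leq j<R$. The bijections are chosen so that
\begin{equation}\label{eq: relations}
b_1a^Mb_1=a^{2\rho}\iota_1a^{-2\rho},\qquad
b_1\,a^{(2j+1)\rho}\iota_ja^{-(2j+1)\rho}\,b_1=a^{(2j+2)\rho}\iota_{j+1}a^{-(2j+2)\rho}.
\end{equation}
This is possible because each identity only asks one bijection to carry a perfect matching to another. By \eqref{eq: relations}, each $\iota_j$ is a conjugate of $a^M$, given by a word of even length $O_\rho(1)$.

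Finally, the restriction of $b_1$ to the non-special points, and the permutations $b_2,\ldots,b_{D-2}$ of $[n]$, are independent uniform involutions with at most one fixed point. We take $S=\{a,a^{-1},b_1,\ldots,b_{D-2}\}$, which has $D$ elements with high probability.

\subsection{First properties}

Consider the Schreier graph of the action on $[n]$. Let $\Gamma$ be its deterministic part, made of the $a$-edges and the $b_1$-edges between special points. The other edges are \textit{random edges}. A \textit{port} is a pair $(x,b_i)$ whose edge is random.

\begin{lemma}\label{lem: Gamma}
\begin{enumerate}
\item A non-empty closed path of $\Gamma$ labelled by a reduced word has length at least $\rho$.
\item From any point, and with any one first letter forbidden, there are two different ports each of which is the first port crossed by some reduced word of length at most $4$.
\end{enumerate}
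\end{lemma}
\begin{proof}
(a) Such a path contains a cycle. A cycle of $a$-edges has length at least $k$. Any other cycle arrives by a $b_1$-edge at a special point of $V$, and must then follow $a$-edges to another special level.

(b) From a point of $V\cup Q$, one of the directions $a^{\pm1}$ is allowed, and two of the next three points in this direction are non-special. From a point of $E$, go to $P_2$ by $b_1$ or $b_1a$, and then apply $b_1a$ or $b_1a^{-1}$.
\end{proof}

\begin{lemma}\label{lem: gap}
There exists $\gamma=\gamma(\rho)>0$ such that, with high probability, $S$ generates $\kS_n$ and has gap $\gamma$.
\end{lemma}
\begin{proof}
We first note that if $A,B$ are large sets with $|A\cap B|\geq c|A\cup B|$, then $\Alt(A\cup B)$ is a product of $O_c(1)$ copies of $\Alt(A)$ and $\Alt(B)$. Indeed, an even permutation of $A\cup B$ is a product of $O_c(1)$ even permutations with support size at most $|A\cap B|/3$, and each of these is conjugated into $\Alt(A)$ by an element of $\Alt(B)$.

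The sets $a^{jf}P$, $0\leq j<M$, cover $V$, and consecutive ones share $q$ points. With high probability $b_1Q\subset V$, so that $V\cup b_1V=[n]$. Since also $|V\cap b_1V|\geq n/2$, the group $\Alt([n])$ is then a product of $O_\rho(1)$ of the groups $\Alt(a^{jf}P)$ and $\Alt(b_1a^{jf}P)$.

Let $v$ be a unit eigenvector of the walk, with eigenvalue $\pm(1-\eta)$, in an irreducible representation that is neither trivial nor the sign. Then $\|sv\mp v\|^2\leq 2D\eta$ for all $s\in S$, so words of even length $O_\rho(1)$ move $v$ by $O_\rho(\sqrt\eta)$. By \eqref{eq: Kassabov} the same is true of all elements of the groups above, and hence of all elements of $\Alt([n])$. The average of $\sigma v$ over $\sigma\in\Alt([n])$ is $0$, so $1=O_\rho(\sqrt\eta)$. Finally, by our choice of the sign of $a$, the eigenvalue of the sign representation has modulus $|D-4|/D<1$.
\end{proof}

For $m\geq 5$, set $U=\{0\}\times[m]\subset P$. The generators do not depend on $m$.

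\begin{lemma}\label{lem: twist}
There exist $T_0\geq 1$ and $p_0>0$, depending only on $\rho$ and $m$, such that $\mu_{T_0}$ is at least $p_0$ times the uniform measure on $\Alt(U)$.
\end{lemma}
\begin{proof}
The $3$-cycles $(j\ j{+}1\ j{+}2)$, $j\leq m-2$, generate $\Alt(U)$. They are the conjugates of $(1\,2\,3)$ by the first powers of $(1\,2\,\cdots\,2q-1)$. Each element of $\Alt(U)$ is thus given by a word of even length $O_{\rho,m}(1)$, and we pad these words to a common length with factors $b_1b_1$.
\end{proof}

\section{List recovery}\label{s: list}

In this section $\eps>0$ is small, $\ell$ and $C$ are large constants, and $L=\lceil C\ln n\rceil$. All words are reduced and have length at most $2L$. Two points are \textit{near} if their distance in $\Gamma$ is at most $\sqrt L$. Balls of radius $O(\sqrt L)$ in $\Gamma$ have $n^{o(1)}$ points.

We will often reveal the random edges one at a time, as paths cross them. As long as $o(n)$ edges have been revealed, a new port leads to any given point with conditional probability $O(1/n)$.

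\subsection{Itineraries and good words}

A word $w$ and a point $u\in U$ define a path from $u$ to $w(u)$. A step along a random edge is a \textit{crossing}. Although $w$ is reduced, the path can go around a cycle of $\Gamma$ and cross back. To record this we keep a stack of oriented edges, initially empty. A crossing is a \textit{pop} if it follows the top edge of the stack backwards, and this edge is then removed. Any other crossing is a \textit{push}, and its edge is added to the stack.

A push \textit{survives} if it is never popped. The surviving edges, in order, form the \textit{itinerary} of $u$. Cutting $w$ after each crossing splits it into \textit{runs}. Cutting it only after each surviving push splits it into \textit{segments}.

We call $w$ \textit{regular} if the following two conditions hold.
\begin{enumerate}[label=(R\arabic*)]
\item For each $u\in U$, all segments have length at most $\sqrt L$.
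\item The heads of the different oriented edges pushed by the $m$ paths are at $\Gamma$-distance more than $4\sqrt L$ from one another and from $U$.
\end{enumerate}
Under (R1), a path is always near the head of its top edge, or near $U$ if its stack is empty. For a regular word, call \textit{cluster} the set of points near one of these heads, or near $U$ for the \textit{root} cluster. The clusters are disjoint, and two points of different clusters are not near. Each pushed edge goes from the cluster of the previous top edge to the cluster of its own head. By (R2), no edge is pushed in both directions. Hence \textit{the clusters and the crossed edges form a tree}, in which itineraries are simple paths starting at the root.

A point $u\in U$ is \textit{good} for $w$ if the following two conditions hold.
\begin{enumerate}[label=(G\arabic*)]
\item The word begins with at most $\rho$ letters $a^{\pm1}$ followed by a letter $b_i$, and this first crossing survives.
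\item The segments longer than $\ell$ have total length at most $\eps L$.
\end{enumerate}
Let $U_w$ be the set of good points. We say that $w$ is \textit{good} if it is regular and $|U_w|\geq m/2$. In that case, by (G1), the paths of different good points stay in different branches of the tree, so they cross disjoint sets of edges.

\begin{lemma}\label{lem: good}
There exists $\ell=\ell(\eps)$ such that the following holds if $\rho$ is large enough in terms of $\eps$. For all fixed $C$ and $m$, with high probability, for every $\sqrt L\leq j\leq 2L$, a uniform reduced word of length $j$ is good with probability at least $1-\eps$.
\end{lemma}
\begin{proof}
First fix the generators and $u$, and draw the letters one at a time. Set $c=D^{-4}$. By Lemma \ref{lem: Gamma} (b), given the past, a run is longer than $4i$ with probability at most $(1-c)^i$, and the next crossing is a pop with probability at most $1-c$. By Lemma \ref{lem: Gamma} (a), a pop can directly follow a push only after a run longer than $\rho$, which has probability at most $\theta:=(1-c)^{\lfloor\rho/4\rfloor}$.

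Let $\xi_i$ be the number of pops between the $i$-th push and the next one. The $\xi_i$ are dominated by independent variables $\xi$ with $\bbP(\xi\geq x)=\theta(1-c)^{x-1}$ for $x\geq 1$. For small $\theta$, a union bound and a Chernoff bound give
\begin{equation}\label{eq: pops}
\bbP(\xi_{i+1}+\cdots+\xi_{i+x}\geq x)\leq\min\left(x\theta,\,e^{-c'x}\right),
\end{equation}
where $c'>0$ depends only on $D$. If the first push is popped, then $\xi_1+\cdots+\xi_x\geq x$ for some $x$. So the probability that (G1) fails tends to $0$ as $\rho\to\infty$.

A segment with $x\geq 1$ pops consists of at most $3x$ runs, and implies one of the events in \eqref{eq: pops}. With probability $1-o(1)$, all segments therefore have $O(\ln L)$ runs of length $O(\ln L)$, which gives (R1). Moreover, the total length of the segments longer than $\ell$ is at most the total length of the runs longer than $\ell$, plus $3\ell$ times the number of pops. Its expectation is $O(\ell(1-c)^{\ell/4}+\ell\theta)L$. Choosing first $\ell$ and then $\rho$, each point is good with probability at least $1-\eps/4$. By Markov's inequality, $|U_w|\geq m/2$ with probability at least $1-\eps/2$.

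Now fix the word, and reveal the random edges along its $m$ paths. With probability $1-n^{-1+o(1)}$, each new edge lands at distance more than $4\sqrt L$ from $U$ and from the earlier landing points. Assume this and (R1). We claim, by induction, that each push follows its edge in the direction in which it was revealed. Indeed, a crossing in the opposite direction starts at a landing point. This point is not near $U$, so it is near the head of the top edge, and hence equal to it. The crossing is then a pop. This proves the claim, and (R2) follows. We conclude by Markov's inequality over the generators and a union bound over $j$.
\end{proof}

From now on $\ell$ is given by Lemma \ref{lem: good}. We choose $C$ and $\rho$, depending only on $\eps$, so large that Lemma \ref{lem: good} applies and
\begin{equation}\label{eq: parameters}
\frac{7}{C}+\frac{12}{\rho}\leq\frac{\eps}{3\ell}.
\end{equation}
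In particular $C\geq1/\eps$ and $\rho>2\ell$.

\subsection{Itineraries rarely merge}

Fix $0<\delta<1$ and set $N_0=\lfloor n^{1-\delta/2}\rfloor$. Given $U'\subset U$ and a good word $w$ with $U'\subset U_w$, we say that $w$ \textit{crosses} an edge if one of its paths from $U'$ does, in either direction. A \textit{link} of $w$ is a pair $(e,e')$ of consecutive edges in the itinerary of a point of $U'$. The head of $e$ is then near the tail of $e'$.

For a sequence $w_0,w_1,\ldots$ of such words, an edge is \textit{old} at time $i$ if one of $w_0,\ldots,w_{i-1}$ crosses it, and \textit{new} otherwise. A \textit{merge} at time $i$ is a link $(e,e')$ of $w_i$ with $e$ new and $e'$ old.

\begin{lemma}\label{lem: merges}
There exists $K=K(C,\delta)$, not depending on $m$, such that the following holds with high probability. For all $U'\subset U$, all $N\leq N_0$, and all good words $w_0,\ldots,w_N$ with $U'\subset U_{w_i}$, there are at most $K(N+1)$ merges in total.
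\end{lemma}
\begin{proof}
Fix $U'$ and any words $w_0,\ldots,w_N$. Reveal in order the random edges along their paths from $U'$. There are at most $2mL(N+1)$ of them. Call an edge a \textit{hit} if it lands near an endpoint of a previously revealed edge. This has conditional probability at most $n^{-\delta/2+o(1)}$. The probability of at least $K(N+1)$ hits is thus at most
\begin{equation}
\binom{2mL(N+1)}{K(N+1)}\,n^{(-\delta/2+o(1))K(N+1)}\leq n^{-\delta K(N+1)/3}.
\end{equation}
There are at most $n^{3C(\ln D)(N+1)}$ sequences of words. With $K=\lceil(9C\ln D+3)/\delta\rceil$, a union bound over $U'$, $N$ and the words shows that with high probability no sequence has that many hits.

If the words are as in the statement and $(e,e')$ is a merge at time $i$, then $e$ is revealed during the exploration of $w_i$, from its tail, and it is a hit. Different merges give different hits.
\end{proof}

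\subsection{Few words send many points into a short list}

\begin{proposition}\label{prop: list}
Let $\eps$ be small enough and let $\delta,\beta\in(0,1)$. If $m$ is large enough, the following holds with high probability. For every $\Lambda\subset[n]$ with $|\Lambda|\leq n^{1-\delta}$, at most $e^{\sqrt\eps L}$ good words $w$ satisfy $|w(U_w)\cap\Lambda|\geq\beta m$.
\end{proposition}
\begin{proof}
Take $m$ such that $m':=\lceil\beta m\rceil\geq100K$, and fix generators satisfying Lemma \ref{lem: merges}. Fix $\Lambda$ and a set $U'\subset U$ of size $m'$. Let $\cW$ be the set of good words with $U'\subset U_w$ and $w(U')\subset\Lambda$. There are at most $2^m$ choices for $U'$, so it suffices to prove that
\begin{equation}\label{eq: goal}
|\cW|\leq e^{O(\eps\ln(1/\eps))L}.
\end{equation}

Let $w_0,w_1,\ldots$ be independent and uniform in $\cW$. Let $p(e)$ be the probability that $w_0$ crosses $e$, and $p(e\vee e')$ the probability that it crosses $e$ or $e'$. Let $A_N$ be the expected number of merges at time $N$, and $B_N$ the expected number of links $(e,e')$ of $w_N$ with $e$ old and $e'$ new. These two types of links alternate along an itinerary, so $B_N\leq A_N+m'$. By Lemma \ref{lem: merges}, $A_1+\cdots+A_N\leq2KN$ for $N\leq N_0$. Summing by parts, we get
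\begin{equation}\label{eq: harmonic}
\sum_{N=1}^{N_0}\frac{A_N+B_N}{N}\leq(4K+m')\ln n\leq2m'\ln n.
\end{equation}

\textit{Step 1: most itineraries avoid rare edges.}
Choose $N_1\in[n^{1-3\delta/4},2n^{1-3\delta/4}]$ with $A_{N_1}\leq5K$. Call $e$ \textit{rare} if $p(e)\leq1/(2N_1)$. The last edge of an itinerary has its head near $\Lambda$, so it belongs to a fixed set of at most $n^{1-\delta+o(1)}$ edges. Since $p(1-p)^{N_1}\leq1/N_1$, the expected number of itineraries of $w_{N_1}$ that end with a new edge is $o(1)$.

Any other itinerary that contains a new edge contains a merge. A rare edge is new at time $N_1$ with probability at least $1/2$. The expected number of itineraries of $w_0$ that contain a rare edge is therefore at most $10K+o(1)\leq m'/9$. Call the other itineraries \textit{common}.

\textit{Step 2: consecutive edges are crossed by nearly the same words.}
Let $\phi(e,e')$ be the probability that $w_0$ does not cross $e'$, given that it crosses $e$. Then
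\begin{equation}\label{eq: Jaccard}
\phi(e,e')\leq\left(1-\frac{p(e)}{p(e\vee e')}\right)+\left(1-\frac{p(e')}{p(e\vee e')}\right)\leq\ln\frac{p(e\vee e')^2}{p(e)p(e')}.
\end{equation}
The probability that exactly one of $e,e'$ is new at time $N$ is
\begin{equation}\label{eq: one new}
(1-p(e))^N+(1-p(e'))^N-2(1-p(e\vee e'))^N.
\end{equation}
For $p\geq1/(2N_1)$ we have $\sum_{N=1}^{N_0}(1-p)^N/N=-\ln p+o(1/n)$. So if $e$ and $e'$ are not rare, dividing \eqref{eq: one new} by $N$ and summing gives the right-hand side of \eqref{eq: Jaccard}, up to $o(1/n)$. By \eqref{eq: harmonic}, the sum of $\phi$ over the links of the common itineraries of $w_0$ has expectation at most $3m'\ln n$.

\textit{Step 3: most links are predictable.}
Consider the tree of the edges crossed by a word $w\in\cW$. Call one of these edges \textit{crowded} if it touches a cluster of degree at least $3$. This includes the root, which has degree $m'$. A leaf is either the last cluster of a path, or a cluster where a push is directly followed by a pop, which takes a run longer than $\rho$. So there are at most $m'(1+2L/\rho)$ leaves, and at most three times as many crowded edges.

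Let $\psi(e)$ be the probability that $e$ is crowded for $w_0$, given that $w_0$ crosses it. The sum of $\psi$ over the edges crossed by $w_0$ has expectation
\begin{equation}
\sum_e p(e)\psi(e)\leq3m'(1+2L/\rho).
\end{equation}

Let $e$ be an oriented edge with head $z$. We call $e'$ its \textit{usual successor} if, for more than half of the words of $\cW$ that cross $e$, the edge $e'$ is the only other crossed edge with an endpoint near $z$. There is at most one such edge. A link $(e,e')$ is \textit{predictable} if $e'$ is the usual successor of $e$.

Let $(e,e')$ be a link of some word. Suppose that $w\in\cW$ crosses both $e$ and $e'$, and that $e$ is not crowded for $w$. All endpoints near $z$ of edges crossed by $w$ lie in the cluster of $z$, which has degree at most $2$. So they belong to $e$ and $e'$ only. It follows that $(e,e')$ is predictable whenever $\phi(e,e')+\psi(e)<1/2$.

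By \eqref{eq: parameters}, the expected number of unpredictable links in the common itineraries of $w_0$ is then at most
\begin{equation}
6m'\ln n+6m'(1+2L/\rho)\leq\frac{m'\eps L}{3\ell}.
\end{equation}
We combine this with Step 1 and Markov's inequality. Since $1/9+1/3<1/2$, there is $u\in U'$ such that, for at least half of the words of $\cW$, the itinerary of $u$ has at most $\eps L/\ell$ unpredictable links.

\textit{Step 4: encoding.}
Let $w$ be one of these words. Apart from the first and the last, the segments of $u$ correspond to the links of its itinerary. Replace by a blank every letter of every segment that has length at most $\ell$ and corresponds to a predictable link. By (G2), at most $2\eps L+2\ell\leq3\eps L$ letters remain.

The resulting string determines $w$. Indeed, read it while following the path from $u$. At the start of a blank segment we have just crossed an edge $e$, with head $z$. The segment ends by crossing the usual successor of $e$, from its unique endpoint $z'$ near $z$. It contains no pop because $\ell<\rho$, so before this crossing it follows a path of $\Gamma$ from $z$ to $z'$ of length less than $\ell$. This path is unique by Lemma \ref{lem: Gamma} (a), as $2\ell<\rho$. Therefore
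\begin{equation}
|\cW|\leq2(2L+1)\sum_{i\leq3\eps L}\binom{2L}{i}D^i,
\end{equation}
which proves \eqref{eq: goal}.
\end{proof}

\section{Bounds on entropy}\label{s: entropy}

\subsection{Revealing a random set of cards}

Let $0<\delta<1/10$ and let $X$ be any random element of $\kS_n$. We call $x\in\kS_n$ \textit{heavy} if $\bbP(X=x)\geq n^{-(1-10\delta)n}$.

Let $i_1,\ldots,i_n$ be a uniform ordering of $[n]$, and set $F_j=\{i_1,\ldots,i_j\}$. The \textit{revealed set} is $F=F_j$, where $j$ is uniform in $\{0,\ldots,n-1\}$. It is independent of everything else. Define
\begin{equation}
A(x,F)=\left\{i\notin F\;:\;\bbP\left(X(i)=x(i)\;\middle|\;X|_F=x|_F\right)\geq n^{-1+3\delta}\right\},
\end{equation}
where $F$ is held fixed inside the probability.

\begin{lemma}\label{lem: heavy}
If $x$ is heavy, then $|A(x,F)|\geq4\delta^2n$ with probability at least $2\delta$ over $F$.
\end{lemma}
\begin{proof}
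Write $\bbP(X=x)$ as the product of $n$ conditional probabilities along the ordering. At most $\frac{1-10\delta}{1-3\delta}n\leq(1-7\delta)n$ of them are smaller than $n^{-1+3\delta}$. Hence $|A(x,F)|/(n-|F|)$ has expectation at least $7\delta$. This ratio is at most $1$, and it is less than $4\delta$ if $n-|F|\geq\delta n$ and $|A(x,F)|<4\delta^2n$. We conclude since $\bbP(n-|F|<\delta n)\leq\delta$.
\end{proof}

Let $W=(s_1,\ldots,s_T)$ be $T$ steps of the walk, independent of $X$. Set $G=s_T\cdots s_1$ and $Z=XG$. For $z\in[n]$, define the list
\begin{equation}
\Lambda(z)=\left\{i\notin F\;:\;\bbP\left(Z(i)=z\;\middle|\;F,Z|_F\right)\geq n^{-1+\delta}\right\}.
\end{equation}
It is a function of $z$, $F$ and $Z|_F$. The probabilities sum to at most $1$ over $i$, so $|\Lambda(z)|\leq n^{1-\delta}$.

For $i\notin F$, let $r_i$ be the value at $z=Z(i)$ of the ratio
\begin{equation}
\frac{\bbP(Z(i)=z\mid F,Z|_F,W)}{\bbP(Z(i)=z\mid F,Z|_F)}.
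\end{equation}
We call the card $i$ \textit{sensitive} if $r_i>n^{2\delta}$. Given $W$, knowing $Z$ on $F$ is the same as knowing $X$ on $GF$. Therefore
\begin{equation}\label{eq: transfer}
\text{if $G(i)\in A(X,GF)$ and $i$ is not sensitive, then $i\in\Lambda(Z(i))$.}
\end{equation}

\begin{lemma}\label{lem: lossy}
For large $n$, the expected number of sensitive cards is at most $T\ln D/(2\delta\ln n-1)$.
\end{lemma}
\begin{proof}
Fix $F$ and $i\notin F$. We have $\bbE[1/r_i]\leq1$, and $\ln r+1/r-1\geq0$ for all $r>0$. Thus
\begin{equation}
I(Z(i);W\mid Z|_F)=\bbE[\ln r_i]\geq\bbE[\ln r_i+1/r_i-1]\geq(2\delta\ln n-1)\,\bbP(i\text{ is sensitive}).
\end{equation}
For each ordering, the chain rule gives $\sum_jI(Z(i_{j+1});W\mid Z|_{F_j})=I(Z;W)\leq T\ln D$. The result follows, since the expected number of sensitive cards is $\sum_j\frac{n-j}{n}\,\bbP(i_{j+1}\text{ is sensitive for }F_j)$.
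\end{proof}

\subsection{Recovering the first steps of the walk}

Set $\Delta_t=H(X_{t+1})-H(X_t)$. Since $\Delta_t=I(s_1;X_{t+1})$, this sequence is non-increasing by the data processing inequality.

\begin{proof}[Proof of Theorem \ref{thm: entropy}]
Let $\eps$ be small. Choose $\ell$, $C$ and $\rho$ as in Section \ref{s: list}, and let $\gamma$ be given by Lemma \ref{lem: gap}. These depend only on $\eps$. Let $0<\delta<1/10$, and set
\begin{equation}
\eta=\eps\delta,\qquad\beta=\eta\delta^2/2,\qquad T=2L+\lceil3\gamma^{-1}\ln n\rceil.
\end{equation}
Let $m$ be a constant, large in terms of all these parameters. For large $n$, fix generators satisfying Lemmas \ref{lem: gap} and \ref{lem: good} and Proposition \ref{prop: list}. Let $X$ have law $\mu_t$, so that $Z=XG$ has law $\mu_{t+T}$. We will prove, uniformly in $t$, that
\begin{equation}\label{eq: production}
\Delta_t\geq h\,\bbP(X\text{ is heavy})-3\sqrt\eps.
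\end{equation}
This is the theorem, up to renaming $\eps$ and $\delta$.

\textit{Step 1: a shuffle of $U$.}
Cut the steps that follow time $L$ into $\lfloor\sqrt L/T_0\rfloor$ consecutive blocks of $T_0$ steps. By Lemma \ref{lem: twist}, on an enlarged probability space we can \textit{mark} each block with probability $p_0$, independently from block to block, in such a way that the product of a marked block is uniform on $\Alt(U)$. Let $J$ be a uniformly chosen marked block. With probability $1-o(1)$ the number of marked blocks is at least half its mean. So, for any events $\cB_j$ indexed by the blocks and not involving the choice of $J$,
\begin{equation}\label{eq: J}
\bbP(\cB_J\text{, or no block is marked})\leq2\max_j\bbP(\cB_j\mid j\text{ is marked})+o(1).
\end{equation}

Fix a block $j$ and condition on its being marked. Write $G=G^+\pi G^-$, where $\pi$ is the product of the block. Then $X$, $G^+$, $\pi$, $G^-$ and $F$ are independent. Let $w_j$ be the reduced form of the inverse of the word preceding the block, and set $Y=w_j(U_{w_j})$. This is the set of cards that occupy good points of $U$ when the block starts. By Lemma \ref{lem: good}, $w_j$ is good with probability at least $1-\eps-o(1)$. The lists $\Lambda(z)$ remain those defined from the unconditioned law of $Z$.

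\textit{Step 2: three unlikely events.}
Let $\cB^1$ be the event that more than $\delta^2m/2$ cards are sensitive. The bound of Lemma \ref{lem: lossy} is at most a constant that does not depend on $m$. So, without conditioning, $\bbP(\cB^1)\leq\eta$ for large $m$.

Let $\cB^2_j$ be the event that $w_j$ is good and $|A(X,GF)|\geq4\delta^2n$, but $|GY\cap A(X,GF)|<\delta^2m$. The set $GF$ has the law of $F$ and is independent of $(X,G^+,\pi,G^-)$. Condition on $X$, $GF$, $\pi$ and $G^-$. Then $A(X,GF)$ is fixed, and $GY$ is the image under $G^+$ of a fixed set of at least $m/2$ points. Now $G^+$ consists of at least $3\gamma^{-1}\ln n$ steps, so it sends any two points to a pair that is uniform up to $o(1)$ in total variation. By Chebyshev's inequality, $\cB^2_j$ has conditional probability at most $2/(\delta^2m)+o(1)\leq\eta$.

Let $\cB^3_j$ be the event that at least $\delta^2m/2$ cards $i\in Y$ satisfy $i\in\Lambda(Z(i))$, but $|Y\cap\Lambda(z)|<\beta m$ for all $z$. Let $Y'=w_j(U)\setminus F$ be the set of unrevealed cards in $U$. The event requires $|Y'|\geq3$. Let $\sigma$ be uniform in $\Alt(Y')$, and replace $\pi$ by $\pi G^-\sigma(G^-)^{-1}$. This preserves the joint law and replaces $Z$ by $Z\sigma$. It does not change $Y$, $Z|_F$ or the lists. For $i\in Y'$ the position $Z\sigma(i)$ is uniform in $Z(Y')$, so the average over $\sigma$ of the number of $i\in Y$ with $i\in\Lambda(Z\sigma(i))$ is
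\begin{equation}
\frac1{|Y'|}\sum_{z\in Z(Y')}|Y\cap\Lambda(z)|.
\end{equation}
By Markov's inequality, $\cB^3_j$ has conditional probability at most $2\beta/\delta^2=\eta$.

By \eqref{eq: J}, the event $\cB=\cB^1\cup\cB^2_J\cup\cB^3_J$ has probability at most $6\eta$.

\textit{Step 3: the list of candidates.}
Let $\cL(Z,F)$ be the set of good words $w$ such that $|w(U_w)\cap\Lambda(z)|\geq\beta m$ for some $z$. By Proposition \ref{prop: list}, it has at most $ne^{\sqrt\eps L}$ elements. Let $\cL(Z)$ be the set of words that belong to $\cL(Z,F)$ with probability at least $\delta$ over $F$. It depends only on $Z$, and $|\cL(Z)|\leq\delta^{-1}ne^{\sqrt\eps L}$.

Suppose that $w_J$ is good, that $|A(X,GF)|\geq4\delta^2n$, and that $\cB$ does not occur. Then at least $\delta^2m$ cards $i\in Y$ have $G(i)\in A(X,GF)$. By \eqref{eq: transfer}, at least $\delta^2m/2$ of them satisfy $i\in\Lambda(Z(i))$. Since $\cB^3_J$ fails, $w_J\in\cL(Z,F)$.

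Now condition on everything except $F$. Outside an event of probability $9\eps$, the word $w_J$ is good (by \eqref{eq: J}) and $\cB$ has conditional probability at most $\delta$ (by Markov's inequality). If in addition $X$ is heavy, Lemma \ref{lem: heavy} gives $w_J\in\cL(Z)$.

The reduced form $\bar w_L$ of $s_L\cdots s_1$ is obtained from $w_J^{-1}$ by multiplying by at most $\sqrt L$ letters, and $n\leq e^{\eps L}$. So there is a set of at most $e^{2\sqrt\eps L}$ words, determined by $Z$, that contains $\bar w_L$ with probability at least $\bbP(X\text{ is heavy})-9\eps$.

\textit{Step 4: conclusion.}
Distinguish whether $\bar w_L$ lies in this set, or else in the set given by \eqref{eq: tree}, or in neither. This gives
\begin{equation}
H(\bar w_L\mid Z)\leq2\sqrt\eps L+\big(1-\bbP(X\text{ is heavy})+9\eps\big)hL+o(L).
\end{equation}
Since $H(\bar w_L)=hL+o(L)$, we obtain $I(\bar w_L;Z)\geq(h\,\bbP(X\text{ is heavy})-3\sqrt\eps)L$. On the other hand,
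\begin{equation}
I(\bar w_L;Z)\leq I(s_1,\ldots,s_L;Z)=H(X_{t+T})-H(X_{t+T-L})\leq L\Delta_t.
\end{equation}
This proves \eqref{eq: production}.
\end{proof}

\subsection{From entropy to cutoff}\label{s: proof main}

\begin{proof}[Proof of Theorems \ref{thm: main} and \ref{thm: expanders}]
Let $\eps>0$ be small, and set $t^-=\lfloor(1-\eps)t_n\rfloor$ and $t^+=\lceil(1+\sqrt\eps)t_n\rceil$. By \eqref{eq: tree}, with probability $1-o(1)$ the permutation $X_{t^-}$ lies in a fixed set of size at most $n^{(1-\eps+o(1))n}$. In particular $d_S(t^-)\to1$, uniformly in the choice of the generators.

Let $\gamma\leq1$ be given by Theorem \ref{thm: entropy}, and apply that theorem with $\delta=\gamma\eps/(1+h)$. Here we use that $\gamma$ does not depend on $\delta$. Write $\alpha_t=\bbP(\mu_t(X_t)\geq n^{-(1-\delta)n})$. Since $\delta<\eps$, the previous paragraph shows that $\alpha_{t^-}\to1$. Hence $\Delta_t\geq\Delta_{t^-}\geq h-2\eps$ for all $t\leq t^-$. The entropy never exceeds $\ln n!\leq ht_n$, so
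\begin{equation}
(t^+-t^-)\Delta_{t^+}\leq ht_n-(h-2\eps)t^-=O(\eps t_n).
\end{equation}
Thus $\Delta_{t^+}=O(\sqrt\eps)$. A second use of Theorem \ref{thm: entropy} gives $\alpha_{t^+}=O(\sqrt\eps)$.

After removing a mass $O(\sqrt\eps)$, the measure $\mu_{t^+}$ therefore has density at most $n^{\delta n}$ with respect to the uniform measure. After $\lceil\eps t_n\rceil$ more steps, the $L^2$ distance from this density to its mean is at most $n^{\delta n/2}e^{-\gamma\eps t_n}$, which tends to $0$. We conclude that
\begin{equation}
d_S\left(t^++\lceil\eps t_n\rceil\right)=O(\sqrt\eps),
\end{equation}
which is Theorem \ref{thm: expanders} after renaming $\eps$. Theorem \ref{thm: main} follows by letting $\eps$ tend to $0$ slowly enough with $n$.
\end{proof}

\section{Some comments on the generating sets}

Our generators are random but not uniform: they satisfy the relations \eqref{eq: relations}. As $\rho$ grows these relations become long, which is why they cost a vanishing fraction of the entropy. They are used only in Lemmas \ref{lem: gap} and \ref{lem: twist}. We do not prove cutoff for a uniform random pair of permutations, whose mixing time is studied in \cite{HSZ15}. For such a pair, words of bounded length move almost every card, and Lemma \ref{lem: twist} fails.

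The gap in Theorem \ref{thm: expanders} depends on $\eps$, so we do not claim that the graphs of Theorem \ref{thm: main} form a family of expanders. The argument also gives no estimate on the cutoff window beyond $o(n\ln n)$.

\end{document}
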